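\documentclass{amsart}
\usepackage{amssymb}
\usepackage{euscript}
\usepackage{hyperref}

\numberwithin{equation}{section}
\renewcommand{\subsection}[1]{\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bV}{\mathbb V}
\newcommand{\scrA}{\EuScript A}
\newcommand{\scrB}{\EuScript B}
\newcommand{\scrE}{\EuScript E}
\newcommand{\scrH}{\EuScript H}
\newcommand{\scrI}{\EuScript I}
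\newcommand{\scrN}{\EuScript N}
\newcommand{\scrO}{\EuScript O}
\newcommand{\scrT}{\EuScript T}
\newcommand{\scrV}{\EuScript V}
\newcommand{\frakm}{\mathfrak m}
\newcommand{\bfd}{\mathbf d}
\newcommand{\str}{\operatorname{str}}
\newcommand{\End}{\mathit{End}}
\newcommand{\Hom}{\mathit{Hom}}
\newcommand{\Cone}{\mathit{Cone}}
\newcommand{\HP}{\mathit{HP}}
\newcommand{\HC}{\mathit{HC}}
\newcommand{\ch}{\mathit{ch}}
\newcommand{\Ch}{\mathit{Ch}}

\begin{document}
\title[Integrality of Stokes data]{Integrality of Stokes data for quantum connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Stokes data of the quantum connection are integral, for any closed monotone symplectic manifold with a smooth anticanonical divisor. In general, this is a statement about supertraces. When quantum multiplication by $c_1$ has simple eigenvalues, it gives a lattice on which both Stokes matrices have integer entries. For such Fano varieties, if the cohomology is generated by divisors, we deduce the compatibility of the Gamma class rational structure with the Stokes structure from Gamma conjecture I.
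\end{abstract}

\maketitle

\section{Introduction}
Throughout, $M$ is a closed symplectic manifold with $[\omega_M] = c_1(M)$, for instance a Fano variety. Its quantum connection is the operator
\begin{equation} \label{eq:quantum}
\nabla_{\partial_q} x = \partial_q x + q^{-1} c_1(M) \ast_q x, \qquad x \in H^*(M;\bC)[q^{\pm 1}],
\end{equation}
where the small quantum product $\ast_q$ weights a rational curve of Chern number $k$ by $q^k$. The coefficients of this equation are integers, and its solutions are expected to have arithmetic properties at every place of $\bQ$. At a prime $p$, Bai, Pomerleano and Seidel \cite{bps} conjecture an overconvergent Frobenius structure governed by the $p$-adic Gamma class, and prove that for toric Fano varieties and Grassmannians. They point out the parallel with older conjectures over $\bC$, in which the ordinary Gamma class defines a lattice compatible with the Stokes phenomenon. This paper is about the complex side of that parallel.

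We first recall the objects involved. Let $\lambda_i$ be the distinct eigenvalues of quantum multiplication by $c_1(M)$ at $q = 1$. Formally near $q = \infty$, the connection splits into pieces of the form $\partial_q + \lambda_i + (\text{regular singular})$ \cite{ps, chen}. Each piece has a $\bZ/2$-graded space $H_i$ of formal solutions, with a formal monodromy $T_i$. After choosing a generic direction, one can lift formal solutions to actual ones on two opposite sectors. Comparing the lifts gives the Stokes matrices $S_\pm$, which are block triangular automorphisms of $\bigoplus_i H_i$. Write
\begin{equation} \label{eq:stokes-ring}
\scrO \subset \End\big(\textstyle\bigoplus_i H_i\big)
\end{equation}
for the subring generated by the projections to the $H_i$, the $T_i^{\pm 1}$, and $S_\pm$. There is also a Fourier-Laplace dual picture, obtained by setting
\begin{equation} \label{eq:fourier}
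t = \nabla_{\partial_q}, \qquad \partial_t = -q.
\end{equation}
This turns $H^*(M;\bC)[q^{\pm 1}]$ into a vector bundle with connection over $t \in \bC \setminus \{\lambda_i\}$, the regularized quantum connection. Let $\bV$ be its $\bZ/2$-graded local system of flat sections.

\begin{example}
For $M = \bC P^2$, the Stokes data are described by three numbers $(a,b,c)$. Unipotence of the monodromy around $q = 0$ says that $a^2+b^2+c^2 = abc$. This equation has a two-parameter family of complex solutions. The one that occurs is $(3,3,3)$, up to signs and mutations \cite{dubrovin, guzzetti}.
\end{example}

The following goes back to Cecotti-Vafa \cite{cecotti-vafa} and Dubrovin \cite{dubrovin}. In this form it is part of \cite[Conjecture 3.4]{kkp}; see also \cite{iritani, ggi}.

\begin{conjecture} \label{th:conjecture}
The Stokes data of \eqref{eq:quantum} are defined over $\bZ$. The underlying lattice of flat sections is given by the classes $\widehat\Gamma_M \Ch(E)$, for $E$ in the topological $K$-theory of $M$.
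\end{conjecture}

The earlier results known to us are of two kinds.
\begin{itemize} \itemsep.5em
\item The conjecture has been verified for particular classes of manifolds. These include projective spaces \cite{guzzetti}, Grassmannians \cite{ggi}, toric varieties \cite{iritani}, complete intersections in projective space \cite{sanda-shamoto}, and del Pezzo surfaces \cite{hkls}. The arguments use an explicit mirror, or explicit knowledge of the quantum product.
\item The general theorems \cite{ps, chen, ps26} concern the formal structure at $q = \infty$, which does not see $S_\pm$. Pomerleano and Seidel observe in \cite[Section 1.2]{ps} that their method would reach the Stokes structure if one knew more about global monodromy in noncommutative geometry.
\end{itemize}
We work under the same hypothesis as \cite{ps}.

\begin{assumption} \label{th:divisor}
There is a smooth symplectic hypersurface in $M$, Poincar\'e dual to $c_1(M)$, whose complement is Weinstein.
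\end{assumption}

This holds for a Fano variety as soon as $|-K_M|$ has a smooth member. That covers the base point free case, and all of dimension $\leq 3$ \cite{shokurov}. Here is our main result.

\begin{theorem} \label{th:main}
Suppose that Assumption \ref{th:divisor} holds.

(i) The monodromy of $\bV$ along any loop has integer supertrace.

(ii) Every element of the ring $\scrO$ has integer supertrace.
\end{theorem}

\begin{corollary} \label{th:factors}
In that situation, take an irreducible local system whose multiplicities in $\bV^{\mathrm{even}}$ and $\bV^{\mathrm{odd}}$ differ. Then it is defined over the ring of integers of a number field, and all its Galois conjugates also occur in $\bV$. If $H^{\mathrm{odd}}(M;\bC) = 0$, this applies to all composition factors of $\bV$.
\end{corollary}

Suppose now that quantum multiplication by $c_1(M)$ has simple eigenvalues; this forces $H^{\mathrm{odd}}(M;\bC) = 0$. Following \cite{dubrovin, ggi}, identify flat sections with $H^*(M;\bC)$, which carries a non-symmetric pairing $[\cdot,\cdot)$ with $[\widehat\Gamma_M\Ch(E), \widehat\Gamma_M\Ch(E')) = \chi(E,E')$. The solutions with pure exponential behaviour form a basis $(A_i)$, normalized up to sign by $[A_i,A_i) = 1$. Up to sign and inversion, the Stokes matrices are the unipotent triangular matrix $S_{ij} = [A_i,A_j)$ and its transpose.

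\begin{corollary} \label{th:simple}
Suppose that Assumption \ref{th:divisor} holds, and that the eigenvalues are simple. Then $S_{ij}^2 \in \bZ$ for all $i,j$. Moreover, there is a lattice spanned by multiples of the $A_i$, on which both Stokes matrices and the pairing have integer entries.
\end{corollary}

Gamma conjecture I \cite{ggi} predicts that the $A_i$ belonging to the largest eigenvalue is a multiple of $\widehat\Gamma_M$. That form of the prediction has counterexamples \cite{ghikls}, so we allow any eigenvalue and any direction. Integrality then determines the other $A_i$ up to a discrete ambiguity. (For a different route from Gamma conjecture I to statements of this kind, see \cite{hkls}.)

\begin{theorem} \label{th:gamma}
Let $M$ be a Fano variety as in Corollary \ref{th:simple}, with $H^*(M;\bQ)$ generated by $H^2(M;\bQ)$. Suppose that one of the $A_i$ is a multiple of $\widehat\Gamma_M$. Then every $A_i$ is a multiple of $\widehat\Gamma_M \Ch(E_i)$ for some $E_i \in K^0(M)$. If $K^0(M)/\mathit{torsion}$ is spanned by line bundles, the $E_i$ can be chosen to form a basis of it.
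\end{theorem}

\begin{remark}
These results fall short of Conjecture \ref{th:conjecture} in several ways. They need Assumption \ref{th:divisor}. Supertraces do not detect extensions, or factors which cancel between even and odd degrees. In the normalized basis, we prove that $S_{ij}^2$ is an integer, and not that $S_{ij}$ is. Finally, the Gamma class enters only through the hypothesis of Theorem \ref{th:gamma}.
\end{remark}

The proof starts from the theorem of \cite{ps} which describes $\bV$, up to constant pieces, as the periodic cyclic homology of a family of smooth and proper dg algebras. Let $R = \bC[t,1/f]$ for a nonzero polynomial $f$, and $Z = \{f \neq 0\} \subset \bC$. Periodic cyclic homology over $R$ carries Getzler's Gauss-Manin connection \cite{getzler, pvv}. We need the following statement about it, and give a complete proof.

\begin{prop} \label{th:pairing}
Let $\scrB$ be a smooth and proper dg algebra over $R$, and $\gamma$ a path in $Z$ from $a$ to $b$. Take a perfect right $\scrB_a$-module $\scrE$, and a left $\scrB_b$-module $\scrN$ with finite-dimensional cohomology. Transport $\ch(\scrE) \in \HP_0(\scrB_a)$ along $\gamma$, and apply the map $\HP_0(\scrB_b) \rightarrow \bC$ induced by tensoring with $\scrN$. The result is an integer.
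\end{prop}

For a family of varieties, this comes from topological $K$-theory. In general one has only the lattice conjecture \cite{blanc}, which we neither use nor prove. Instead, we keep $\scrE$ alive along $\gamma$ as a complex with small curvature. To stop the curvature from accumulating, we cut $\gamma$ into $N$ pieces and apply a smoothing operation after each one. Each such operation adds a complex parameter. For large $N$, tensoring with $\scrN$ produces a family of finite-dimensional operators on a ball, invertible on the boundary, and its Chern number is the integer in question.

Two ideas here are borrowed. The use of almost flat objects to obtain integer values of cyclic cocycles is due to Connes-Gromov-Moscovici \cite{cgm}, and the Chern character forms are Quillen's \cite{quillen85, quillen89}. For parallel transport in the cyclic homology of Banach algebras, compare \cite{yashinski}.

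Section \ref{sec:background} fixes the algebraic setup. Section \ref{sec:gevrey} shows that cyclic cocycles can be chosen with controlled growth. Section \ref{sec:gaussian} constructs the smoothing operation, and Section \ref{sec:transport} proves Proposition \ref{th:pairing}. The results on the quantum connection are derived in Sections \ref{sec:stokes} and \ref{sec:gamma}.

\section{Background on cyclic homology} \label{sec:background}

\begin{convention}
Gradings are cohomological. Commutators and tensor products follow the Koszul sign rule. The variable $u$ has degree $2$, and series in $u$ are understood in the graded sense. A subscript $t \in Z$ denotes the fibre at that point.
\end{convention}

A \emph{free dga} is freely generated, as a graded algebra, by elements $v_1,v_2,\dots$ such that $dv_i$ involves only earlier generators. It is \emph{finite} if there are finitely many generators. For a free dga $F$, let $\bfd: F \rightarrow \Omega^1F$ be the universal derivation, of degree $0$. Write $F_\natural$ and $\Omega^1F_\natural$ for the quotients by commutators with $F$, and define $\beta(a\, \bfd a') = [a,a']$. With a symbol $\epsilon$ of degree $-1$, set
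\begin{equation} \label{eq:x-complex}
\begin{aligned}
& X(F) = F \oplus \epsilon\, \Omega^1F_\natural, \\
& \partial(c_0 + \epsilon c_1) = dc_0 + \beta c_1 + \epsilon(-dc_1 + u\, \bfd c_0).
\end{aligned}
\end{equation}
This is the $X$-complex of \cite{cuntz-quillen}, a quotient of the normalized Hochschild mixed complex. The quotient map is a quasi-isomorphism, because $\Cone(\Omega^1F \rightarrow F \otimes F)$ is a semifree resolution of the diagonal bimodule. So $X(F)((u))$ computes $\HP_*(F)$. It has a basis of \emph{words} $v_{i_1}\cdots v_{i_\ell}$ and $\epsilon\, v_{i_1}\cdots v_{i_{\ell-1}} \bfd v_{i_\ell}$, and we call $\ell$ the length of the word.

A \emph{twisted homomorphism} from $G$ to $F$ is a triple $(V,x,\pi)$. Here $V$ is a finite-dimensional graded vector space, $x \in \End(V) \otimes F$ is a strictly triangular matrix of degree $1$, and $\pi: G \rightarrow \End(V) \otimes F$ is a homomorphism of graded algebras, subject to
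\begin{equation} \label{eq:twisted}
dx + x^2 = 0, \qquad d\pi(a) + [x,\pi(a)] = \pi(da).
\end{equation}
This makes $V \otimes F$ into a dg bimodule which is finite semifree on the right. The induced map on cyclic homology is given by the chain map
\begin{equation} \label{eq:induced}
c_0 + \epsilon c_1 \longmapsto \str\big( \pi(c_0) + \epsilon( \pi(c_1) - \bfd x\, \pi(c_0)) \big).
\end{equation}
Since free dgas are cofibrant, a $G$-action on a complex of vector spaces, or on a semifree $F$-module, can be transferred to any homotopy equivalent one. We will use that without further comment.

Now let $\scrB$ be as in Proposition \ref{th:pairing}. Replacing it by $\scrB \times R$, we may assume that it has an augmentation. We also take it to be cofibrant. The groups $\HP_*(\scrB)$ are vector bundles over $Z$, and commute with base change \cite{pvv}. By \cite[Section 2]{toen-vaquie}, $\scrB$ is a homotopy retract of a finite free dga $F$ over $R$:
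\begin{equation} \label{eq:retract}
\scrB \stackrel{\iota}{\longrightarrow} F \stackrel{\varpi}{\longrightarrow} \scrB, \qquad \varpi\iota \simeq \mathit{id}, \qquad r = \iota\varpi.
\end{equation}
Thus $\HP_*(\scrB)$ is the image of the idempotent $r_*$ on $\HP_*(F)$. The fibres $F_t$ all have the same underlying graded algebra, and only their differentials $d_t$ vary. Put $\xi = \partial_t d_t$, and define $i_\xi: \Omega^1F_\natural \rightarrow F_\natural$ by $i_\xi(\bfd a\, a') = \xi(a)a'$.

\begin{lemma} \label{th:flat}
Pull back $F$ to $\bC[s]/s^j$ by a map $t = t(s)$. Let $c = c_0 + \epsilon c_1$ be a cycle in $X(F)((u))$ such that
\begin{equation} \label{eq:flat}
\partial_s c_0 - u^{-1} t'(s)\, i_\xi(c_1)
\end{equation}
is a boundary in $F_\natural((u))$, modulo $s^{j-1}$. Then $\varpi_*[c]$ is flat for the Gauss-Manin connection, modulo $s^{j-1}$.
\end{lemma}

\begin{proof}
When only the differential varies, \eqref{eq:flat} is the length zero component of Getzler's formula \cite{getzler}, taken modulo commutators. (The sign is fixed by the requirement that it be a chain map.) Hence $r_*\nabla[c]$ maps to zero in the cohomology of $F_\natural((u))$.

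It remains to see that this map is injective on $\HP_*(\scrB)$. The cohomology of $F_\natural$, modulo constants, is the reduced cyclic homology of $F$ \cite{feigin-tsygan}. The Hochschild homology of $\scrB$ is bounded, so $\HP_*(\scrB)$ agrees with $\HC_*(\scrB)$ in high homological degrees. A class in the kernel is therefore a multiple of $\ch(1)$. The augmentation factors through $F_\natural$ and detects such multiples.
\end{proof}

\section{Cocycles with controlled growth} \label{sec:gevrey}

\subsection{Kernels}
A \emph{kernel} is a twisted homomorphism from $F$ to itself. For kernels $K$ and $K'$, morphisms in the derived category of bimodules are computed by the complex
\begin{equation} \label{eq:hom}
\Hom_F(K,K') \oplus \mathit{Der}(F, \Hom_F(K,K'))[-1],
\end{equation}
which is also the linearization of \eqref{eq:twisted}. Its cocycles are exactly the off-diagonal blocks which turn $K[1] \oplus K'$ into a block triangular kernel. In this way, every derived morphism has a cone which is again a kernel.

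Call a kernel \emph{layered} if $V = V_0 \oplus \cdots \oplus V_L$ is divided into levels, such that $x$ and the $\pi(v_i)$ never raise the level, and their level-preserving parts have entries in $R$. The cone of a morphism between layered kernels is layered. Write $K_r = (\bC,0,r)$.

\begin{lemma} \label{th:layered}
In the derived category of bimodules, $K_r$ is a retract of a layered kernel $P$.
\end{lemma}

\begin{proof}
By properness, the left $F$-module $\scrB$ is equivalent to one whose underlying complex $E$ is finite and free over $R$. Then $E \otimes_R F$ is a layered kernel with one level. By smoothness, the diagonal $\scrB$-bimodule is a retract of an iterated cone of shifts of $\scrB \otimes_R \scrB$. Restrict along $\varpi$ on the left, and extend along $\iota$ on the right. This takes the diagonal to $K_r$, and $\scrB \otimes_R \scrB$ to $E \otimes_R F$.
\end{proof}

Fix such a $P$, and a cocycle $e$ in \eqref{eq:hom} representing its idempotent endomorphism with image $K_r$.

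\subsection{Growth conditions}
A cochain on $F_t$ is a homogeneous Laurent series $\psi = \sum_k u^k \psi_k$ of linear functionals on $X(F_t)$. The image of $r^*$ in the cohomology of such cochains is the dual of $\HP_*(\scrB_t)$. Say that $\psi$ is \emph{Gevrey of type $C$} if, for all $k$ and all words $\omega$ of length $\ell$,
\begin{equation} \label{eq:gevrey}
|\psi_k(\omega)| \leq \mathit{const} \cdot C^{k+\ell}\, |k|!.
\end{equation}
An operator $A = \sum_{k \geq 0} u^k A_k$ between $X$-complexes of finite free dgas is \emph{tame} if there is a $C$ with the following property: $A_k\omega$ is a combination of words of length at most $C(k+\ell+1)$, whose coefficients have $\ell^1$-norm at most $C^{k+\ell+1}k!$. Over $R$, we require this uniformly on each compact subset of $Z$.

Compositions of tame operators are tame. Tame operators preserve Gevrey cochains, and the new type is bounded in terms of the old one. The differential $\partial$ and the maps \eqref{eq:induced} are tame. We write $\simeq$ for the existence of a tame chain homotopy.

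\begin{lemma} \label{th:contraction}
Let $G$ be an acyclic finite free dga. Then $X(G)[[u]]$ has a tame contraction $\eta$. Moreover, $\eta_k$ inserts at most $C(k+1)$ new letters into any word.
\end{lemma}

\begin{proof}
The bimodule $\Cone(\Omega^1G \rightarrow G \otimes G)$ is finite semifree and acyclic. So it has a contraction, given by a finite matrix over $G \otimes G^{\mathrm{op}}$. This induces a contraction $\eta_0$ of $X(G)$ at $u = 0$, which has bounded norm and inserts a bounded number of letters. The operator $B = \epsilon\bfd$ only permutes letters, and has norm at most $\ell$ on words of length $\ell$. Since $[\partial,\eta_0] = 1 + u[B,\eta_0]$ commutes with $\partial$, we can take
\[
\eta = \eta_0 (1 + u[B,\eta_0])^{-1}.
\]
The norm of $\eta_k\omega$ is at most $C^{k+1}(\ell+Ck)^k$, which is at most $C^{k+1}e^{\ell+Ck}k!$.
\end{proof}

\subsection{Fredholm kernels}
We now allow $V = V' \oplus V''[w]$, where $V'$ and $V''$ are finite-dimensional. Let $\scrI$ be the algebra of finite matrices on $V$. Let $\scrT$ be the unital algebra generated by $\scrI$, by $\End(V'')$, and by the forward and backward shifts in $w$. Then $\scrT/\scrI = \End(V'')[w^{\pm 1}]$.

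A \emph{Fredholm kernel} is a solution of \eqref{eq:twisted} in $\scrT \otimes F$, with $x$ strictly triangular for a finite filtration, such that there is an $h \in \scrT \otimes F$ of degree $-1$ with
\[
\Pi = 1 - dh - [x,h] \in \scrI \otimes F.
\]
These data extend $\pi$ to the finite free dga $G = F\langle \Pi,h\rangle$, where $dh = 1-\Pi$. Let $J \subset X(G)$ be the subcomplex spanned by the words which contain $\Pi$. On $J$ the supertrace is defined, so \eqref{eq:induced} gives a chain map $\tau: J \rightarrow X(F)$. It is tame, since all matrices are banded and have only finitely many different entries.

The quotient $X(G)/J$ is the $X$-complex of the acyclic dga $G/(\Pi)$. Take its contraction $\eta$ from Lemma \ref{th:contraction}, and regard it as an operator on $X(G)$ which vanishes on $J$. Then $1-[\partial,\eta]$ is a chain map with values in $J$. We get a tame chain map
\begin{equation} \label{eq:index-map}
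T_K = \tau \circ (1 - [\partial,\eta]): X(F)[[u]] \longrightarrow X(F)[[u]].
\end{equation}

\begin{lemma} \label{th:fredholm}
(i) Up to tame homotopy, $T_K$ is independent of $h$.

(ii) If $V$ is finite-dimensional, $T_K \simeq K_*$ is the map \eqref{eq:induced}.

(iii) If $K$ is acyclic, $T_K \simeq 0$.

(iv) If $K$ is finite-dimensional and $K \rightarrow K'$ is a derived isomorphism, then $K_* \simeq T_{K'}$.
\end{lemma}

\begin{proof}
(i) Given two choices, work in $F\langle \Pi,h,\Pi',h'\rangle$. Let $J''$ be spanned by the words containing $\Pi$ or $\Pi'$, and let $\eta''$ be the contraction modulo $J''$. The restriction $A$ of $\eta-\eta'$ to $X(F)$ is a chain map modulo $J''$. So $A - [\partial,\eta''A]$ takes values in $J''$, and its image under $\tau$ is the required homotopy.

(ii) Here $\tau$ is defined on all of $X(G)$, and $\tau\eta$ is a homotopy.

(iii) As a right module, $K$ is semifree and acyclic, so it has a contraction $k$ with finite columns. Then $k\Pi$ is a finite matrix. Replacing $h$ by $h+k\Pi$ makes $\Pi$ zero.

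(iv) The cone is Fredholm, with a block diagonal $h$. Since the supertrace of a block triangular matrix is additive, the associated map is $T_{K'} - T_K$. Now apply (ii) and (iii).
\end{proof}

\begin{lemma} \label{th:compact}
We have $r_*^2 \simeq r_*$. Moreover, $r_* \simeq T$ for a tame chain map $T$ such that $T_k$ takes values in the span of the words of length at most $C(k+1)$.
\end{lemma}

\begin{proof}
The homomorphisms $r^2$ and $r$ are homotopic, so their kernels are isomorphic in the derived category. Lemma \ref{th:fredholm} gives the first statement. For the second, use the Eilenberg telescope
\[
K = \Cone\big(1-e+we: P[w] \longrightarrow P[w]\big).
\]
Modulo $\scrI$, this is the cone of the same map on $P[w^{\pm 1}]$. That is an acyclic finite semifree module over $F[w^{\pm 1}]$, hence contractible. So $K$ is Fredholm. The map $K_r \rightarrow P \subset P[w] \rightarrow K$ is a quasi-isomorphism, and therefore $T = T_K \simeq r_*$.

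Note that $K$ is layered. The $u^k$ term of $1-[\partial,\eta]$ inserts at most $C(k+1)$ letters $h$ or $\Pi$, and only those can raise the level. A term which contributes to the supertrace returns to its starting level. It therefore has at most $C'(k+1)$ factors which lower the level. All its remaining factors are scalars.
\end{proof}

\subsection{The spectral projection}
We can now choose representatives with controlled growth.

\begin{prop} \label{th:cocycles}
Each point of $Z$ has a neighbourhood $U$ with the following properties.

(i) There are degree $0$ cocycles $\psi^1_t,\dots,\psi^d_t$ in the image of $r^*$, holomorphic in $t \in U$ and uniformly Gevrey, whose classes form a basis of $\HP_0(\scrB_t)^\vee$.

(ii) Let $\psi$ be a degree $0$ Gevrey cocycle on $F_t$, for $t \in U$. Then $r^*\psi$ is a linear combination of the $\psi^\alpha_t$, plus the coboundary of a Gevrey cochain. The type of that cochain is bounded in terms of $U$ and the type of $\psi$.
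\end{prop}

\begin{proof}
Fix a large $C_0$. Let $Y$ be the Banach space of functionals whose values on words of length $\ell$ are $O(C_0^\ell)$. By Lemma \ref{th:compact}, each $T_k^*$ maps all functionals into $Y$, its norm on $Y$ is at most $C^{k+1}k!$, and $T_0^*$ has finite rank. Power series of operators on $Y$ with such a bound form an algebra. In that algebra, a series is invertible if its constant term is; this follows from the geometric series and the inequality $k_1! \cdots k_j! \leq (k_1+\cdots+k_j)!$.

At the given point of $Z$, take a small circle around $1$, bounding a closed disc which contains neither $0$ nor any eigenvalue of $T_0^*$ other than $1$. For $t$ nearby, define
\[
\mathsf{P} = \frac{1}{2\pi i} \oint (\zeta - T^*)^{-1} d\zeta.
\]
This is an idempotent chain map on all cochains, holomorphic in $t$. It preserves Gevrey cochains, because $T^*$ takes those to Gevrey series in $Y$, and
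\[
(\zeta-T^*)^{-1} = \zeta^{-1}\big(1 + (\zeta-T^*)^{-1}T^*\big).
\]

Apply $\mathsf{P}$ to a homogeneous basis of the image of $\mathsf{P}_0$ at the given point. The result is a finite basis, over $\bC[u^{\pm 1}]$, of the image $\scrV_t$ of $\mathsf{P}$. This basis is holomorphic in $t$ and uniformly Gevrey. On $\scrV_t$ the map $T^*$ is invertible. On $\ker \mathsf{P}$ the map $1-T^*$ is invertible, and its inverse is another contour integral of the resolvent, so it preserves Gevrey cochains.

On cohomology, $T^*$ is the idempotent $r^*$. It follows that $H^*(\scrV_t)$ is the image of $r^*$, hence dual to $\HP_*(\scrB_t)$. Its dimension in each degree is independent of $t$, so the differential on $\scrV_t$ has constant rank. Choose holomorphic cocycles $\phi^\alpha_t \in \scrV_t$ representing a basis of $H^0$, and put $\psi^\alpha_t = r^*\phi^\alpha_t$. This proves (i).

For (ii), write $\psi = \mathsf{P}\psi + (1-T^*)\psi'$ with $\psi'$ a Gevrey cocycle. The first term is cohomologous, inside $\scrV_t$, to a combination of the $\phi^\alpha_t$. The second term becomes a Gevrey coboundary after applying $r^*$, since $r^*(1-T^*) \simeq 0$. Only finitely many fixed operators have been used, which gives the bound on the type.
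\end{proof}

\section{The Gaussian Chern character} \label{sec:gaussian}

\subsection{Definition}
Take variables $z_1,\dots,z_m$ of degree $0$ and $\bar z_1,\dots,\bar z_m$ of degree $2$, for the moment formal and independent. Let $\frakm$ be the ideal they generate, $d_z$ the de Rham differential in all of them, and $W = \sum_j z_j\bar z_j$. Let $F$ be a free dga over $\bC$ or $\bC[s]/s^j$. For a degree $1$ element $y \in \End(V) \otimes F[[z,\bar z]]$, define the error
\begin{equation} \label{eq:error}
\Xi = dy + y^2 - W.
\end{equation}
Call $y$ \emph{exact} if $\Xi = 0$, and \emph{admissible} if $\Xi \in \frakm^3 + (s)$. The basic exact example, for $m = 1$, is the Bott element $\left(\begin{smallmatrix} 0 & z \\ \bar z & 0\end{smallmatrix}\right)$.

The curvature of $d+d_z+y$ is $\Theta = W + \Xi + d_zy$. Following \cite{quillen89}, set
\begin{equation} \label{eq:chern}
\ch(y) = \str\big( (1 - \epsilon\, \bfd y)\, e^{-\Theta/u} \big).
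\end{equation}
This is a cycle for $\partial + d_z$. To see that, put $c = e^{-\Theta/u}$. The Bianchi identity gives $(d+d_z)c = \beta(\bfd y\, c)$. Modulo commutators, it also gives $(d+d_z)(\bfd y\, c) = \bfd\Theta\, c = -u\, \bfd c$. These are the two components of the claim.

Expand \eqref{eq:chern} as $e^{-W/u}$ times a series in $(\Xi + d_zy)/u$, and integrate its top degree part by the rule
\begin{equation} \label{eq:gauss}
z^\alpha \bar z^{\alpha'} e^{-W/u} \prod_j (\pm dz_j\, d\bar z_j) \longmapsto \delta_{\alpha\alpha'}\, \alpha!\, u^{|\alpha|+2m}.
\end{equation}
The sign is chosen so that the Bott element gives $1$. For real $u>0$, this rule is $(\pm u/2\pi i)^m$ times the usual integral over $\bC^m$. In particular, it kills $d_z$-exact forms.

Suppose that $y$ is admissible. Each factor from $\frakm^3/u$ raises the order in $u$ by at least $1/2$, and the number of other factors is bounded. So the integral is a well-defined cycle in $X(F)((u))$. We denote its class by
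\[
[y] \in \HP_0(F).
\]
A twisted homomorphism takes $y$ to $\pi(y)+x$, and \eqref{eq:induced} takes $\ch(y)$ to $\ch(\pi(y)+x)$.

\begin{lemma} \label{th:properties}
(i) The class $[y]$ depends only on $y$ modulo $\frakm^3$.

(ii) It is additive for block triangular $y$. It is unchanged by tensoring with the Bott element in a new variable.

(iii) If $y$ is exact, and $dk + [y,k] = 1$ for some $k$, then $[y] = 0$.

(iv) Let $F$ be the pullback of \eqref{eq:retract} to $\bC[s]/s^j$. Then $\varpi_*[y]$ is flat modulo $s^{j-1}$.
\end{lemma}

\begin{proof}
(i) Linear interpolation stays admissible. Apply Stokes' theorem in the interpolation parameter.

(ii) Both statements are immediate from \eqref{eq:chern}.

(iii) Consider $y + \sigma k$, for a parameter $\sigma \in [0,\infty)$ of degree $2$. The part of its curvature of form degree zero is $W + \sigma + \sigma^2k^2$. Integrate over $\sigma$ by the rule $\int \sigma^l e^{-\sigma/u} d\sigma = l!\, u^{l+1}$. The result converges $u$-adically, and by Stokes' theorem its boundary is the cycle defining $[y]$, up to sign.

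(iv) We have $\partial_s \Theta = t'(s)\, \xi(y) + [d+d_z+y, \partial_s y]$. Modulo commutators and exact terms, it follows that
\[
\partial_s \str(e^{-\Theta/u}) = -u^{-1} t'(s) \str\big(\xi(y) e^{-\Theta/u}\big).
\]
After integration, this is the hypothesis of Lemma \ref{th:flat}.
\end{proof}

\subsection{The initial element}
We return to the situation of Proposition \ref{th:pairing}.

\begin{lemma} \label{th:initial}
There is an exact $y_0$ over $F_a$, in one pair of variables, with strictly triangular constant term, such that $[y_0] = \iota_*\ch(\scrE)$.
\end{lemma}

\begin{proof}
Let $G \rightarrow \bC[\varepsilon]/(\varepsilon^2-\varepsilon)$ be a free resolution, with $\varepsilon$ among its generators. The module $\scrE \otimes_{\scrB_a} F_a$ is a summand of a finite semifree module. The corresponding splitting gives a twisted homomorphism from $G$ to $F_a$, which takes $\ch(\varepsilon) \in \HP_0(G) = \bC^2$ to $\iota_*\ch(\scrE)$.

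Over $\bC[\varepsilon]/(\varepsilon^2-\varepsilon)$ we have the exact element
\[
\begin{pmatrix} 0 & 1-\varepsilon+z\varepsilon \\ \bar z\,(\varepsilon + z(1-\varepsilon)) & 0 \end{pmatrix}.
\]
Lift its constant term to $G$ by the same formula. The higher terms can then be lifted order by order to an exact element, because the kernel of the resolution is acyclic. At $\varepsilon = 1$ this is the Bott element, and at $\varepsilon = 0$ it is contractible. So its class is $\ch(\varepsilon)$. Take $y_0$ to be its image.
\end{proof}

\subsection{The smoothing operation}
A \emph{curved kernel} is a pair $(x,\pi)$ with coefficients in $F[[z,\bar z]]$, for one pair of variables, which satisfies \eqref{eq:twisted} with the first equation replaced by $dx + x^2 = z\bar z$. If $z$ is a new variable, it takes exact elements $y$ to exact elements $\pi(y)+x$.

\begin{lemma} \label{th:smoothing}
There is a curved kernel $Q$ over $R$, whose constant term is layered, with the following property. If $y$ is an exact element over some $F_t$, with strictly triangular constant term, then so is $Q(y)$, and $[Q(y)] = r_*[y]$.
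\end{lemma}

\begin{proof}
The layered kernel $Q_0 = \Cone(1-e: P \rightarrow P)$ is isomorphic to $K_r \oplus K_r[1]$ in the derived category. Let $K_0$ be the cone of such an isomorphism. It is acyclic and block triangular, with subobject $Q_0$ and quotient $(K_r \oplus K_r[1])[1]$.

Deform the quotient to a curved kernel, by tensoring $K_r$ with the Bott element. We extend this, order by order, to a block triangular curved deformation $K$ of $K_0$. At each order, the obstruction is a cocycle in the complex \eqref{eq:hom} for the pair $(K_0,Q_0)$. That complex is acyclic, so the extension exists. Let $Q$ be the resulting deformation of the subobject.

The constant term of $K(y)$ is an acyclic finite semifree module, so it has a contraction $k$. Then $dk + [K(y),k] \in 1 + \frakm$ is closed and invertible. Hence $K(y)$ satisfies the hypothesis of Lemma \ref{th:properties}(iii). By parts (ii) and (iii) of that Lemma, $[Q(y)] = [r(y)] = r_*[y]$.
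\end{proof}

\section{Transport along a path} \label{sec:transport}

\subsection{The construction}
After a homotopy, we may assume that $\gamma(s)$, $s \in [0,1]$, is a polynomial. Let $D \subset \bC$ be a compact convex neighbourhood of $[0,1]$ with $\gamma(D) \subset Z$.

From now on, truncate $y_0$, and the matrices $x$ and $\pi(v_i)$ which define $Q$, by discarding all terms in $\frakm^4$. They become polynomials. For $s \in D$ and an integer $N$, put $t_j = \gamma(js/N)$. Using variables $z_0$ for $y_0$, and new variables $z_j$ at the $j$-th step, define
\begin{equation} \label{eq:iteration}
y_j = \pi_j(y_{j-1}) + x_j, \qquad j = 1,\dots,N.
\end{equation}
Here $(x_j,\pi_j)$ is the truncated $Q$ at the point $t_j$, and we regard $y_j$ as an element over $F_{t_j}$. So $y = y_N$ is a polynomial in $m = N+1$ pairs of variables. It lives over $F_{\gamma(s)}$, and depends holomorphically on $s$.

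At $s = 0$, it agrees modulo $\frakm^4$ with the exact element $Q^N(y_0)$. So $y$ is admissible modulo any power of $s$. Lemmas \ref{th:properties}, \ref{th:initial} and \ref{th:smoothing} give:

\begin{lemma} \label{th:formal}
To all orders in $s$, the class $\varpi_*[y]$ is the flat section with initial value $\ch(\scrE)$. \qed
\end{lemma}

\subsection{The curvature estimate}
Now let $\bar z_j$ be the complex conjugate of $z_j$. Fix $\rho \geq 1$. For a matrix $A = \sum_\omega A_\omega\, \omega$, where $\omega$ ranges over the words in $F$, define
\begin{equation} \label{eq:norms}
\|A\| = \sum_\omega \|A_\omega\|\, \rho^{\ell(\omega)}, \qquad \|A\|' = \sum_\omega \ell(\omega) \|A_\omega\|\, \rho^{\ell(\omega)}.
\end{equation}
The $\|A_\omega\|$ are operator norms for Hermitian metrics, which we choose as follows. Suppose that the levels of $Q_0$ are $0,\dots,L$. Put
\[
\kappa_j = \max(|z_j|,1/N)^{1/(L+1)}.
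\]
On the copy of $V$ introduced in the $j$-th step, rescale a fixed metric level by level, so that a block which lowers the level by $l$ has its norm multiplied by $\kappa_j^l$. On the space underlying $y_0$, use a fixed metric. Take the tensor product of these metrics.

\begin{lemma} \label{th:estimate}
Let $\rho$ be sufficiently large, then $\lambda>0$ sufficiently small, and then $N$ sufficiently large. For all $s \in D$, the error of $y$ satisfies $\|\Xi\| \leq \lambda/2$ on the ball $\{W \leq \lambda\}$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\rho$, but not on $\lambda$ or $N$.

The level-preserving part of the constant term of $\pi_j(v_i)$ is a scalar matrix. We take $\rho$ to be at least twice its norm. The rest of the constant term has norm $O(\kappa_j)$. The terms which involve $z_j$ or $\bar z_j$ have norm $O(|z_j|\kappa_j^{-L})$, which is also $O(\kappa_j)$. The same applies to $x_j$. For small $\lambda$ and large $N$, all $\kappa_j$ are small, and so
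\[
\|\pi_j(v_i)\| \leq \rho, \qquad \|\pi_j(v_i)\|' \leq C\kappa_j, \qquad \|x_j\|' \leq C\kappa_j.
\]
As $\pi_j$ is a homomorphism, this implies
\begin{equation} \label{eq:contractive}
\|\pi_j(A)\| \leq \|A\|, \qquad \|\pi_j(A)\|' \leq C\kappa_j\|A\|'.
\end{equation}
We may assume that $C\kappa_j \leq 1/2$. By induction the $\|y_j\|'$ are uniformly bounded, and then $\|y_j\|' \leq C'\kappa_j$ for $j \geq 1$.

Let $\Xi_j$ be the error of $y_j$. From \eqref{eq:iteration},
\begin{equation} \label{eq:recursion}
\Xi_j = \pi_j(\Xi_{j-1}) + \pi_j\big((d_{t_j} - d_{t_{j-1}})y_{j-1}\big) + \delta_j(y_{j-1}) + \delta_j^0.
\end{equation}
Here $\delta_j^0$ and $\delta_j$ measure the failure of the two equations for a curved kernel, caused by the truncation. The map $\delta_j$ is a derivation along $\pi_j$. Its values on the generators, as well as $\delta_j^0$, have norm $O(|z_j|^4\kappa_j^{-L})$, hence $O(|z_j|^3)$. So the last two terms of \eqref{eq:recursion} are $O(|z_j|^3)$. Since $|t_j-t_{j-1}| = O(1/N)$, the second term is $O(\|y_{j-1}\|'/N)$. By \eqref{eq:contractive}, earlier errors are not amplified. Therefore
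\[
\|\Xi_N\| \leq C\sum_{j=0}^N |z_j|^3 + \frac{C}{N}\Big(1 + \sum_{j=1}^N \kappa_j\Big).
\]
On our ball, the first sum is at most $\lambda^{3/2}$. By concavity, the average of the $\kappa_j$ is at most $(\sqrt{\lambda/N} + 1/N)^{1/(L+1)}$. Choose $\lambda$ with $C\lambda^{3/2} \leq \lambda/4$, and then let $N$ be large.
\end{proof}

\subsection{The pairing}
Let $\psi$ be a degree $0$ cochain. Pair it with the Gaussian integral of the $l$-th term in the expansion of \eqref{eq:chern}, which is
\[
\frac{(-1)^l}{l!\,u^l} \str\big((1-\epsilon\,\bfd y)(\Xi + d_zy)^l\big)\, e^{-W/u},
\]
and call the result $\Sigma_l$. Since $y$ is a polynomial, $\Sigma_l$ is a finite sum.

\begin{lemma} \label{th:convergence}
In the situation of Lemma \ref{th:estimate}, suppose that $\psi$ is Gevrey of type $C$, with $C \leq \rho$ and $C\lambda \leq 1/2$. Then
\[
\langle \psi, y\rangle = \sum_l \Sigma_l
\]
converges absolutely, and uniformly in $s$. If $\psi$ depends holomorphically on $s$, with uniform bounds, then so does $\langle\psi,y\rangle$. Near $s = 0$, its Taylor series is the pairing of $\psi$ with the formal cycle defining $[y]$.
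\end{lemma}

\begin{proof}
Let $g_l(z,\bar z)$ be the coefficient of the top degree form in $\str((1-\epsilon\,\bfd y)(\Xi+d_zy)^l)$. It has degree $2l-4m$, while $\psi_k$ is supported in degree $2k$. So the polynomial $\psi_k(g_l)$ is homogeneous in $\bar z$, of order
\[
n = l-k-2m.
\]
Its monomials $z^\alpha\bar z^{\alpha'}$ with $\alpha \neq \alpha'$ contribute neither to \eqref{eq:gauss}, nor to the average over a sphere. In polar coordinates, we get
\begin{equation} \label{eq:polar}
\Sigma_l = \frac{(-1)^l}{l!} \sum_{k \leq l-2m} \frac{(n+m-1)!}{(m-1)!}\, \lambda^{-n} \operatorname*{avg}_{W = \lambda}\, \psi_k(g_l).
\end{equation}
Each term of $g_l$ has $2m$ factors $d_zy$ and $l-2m$ factors $\Xi$. We can estimate the supertrace in the metrics chosen above. For fixed $N$, those range over a compact set. By \eqref{eq:gevrey} and Lemma \ref{th:estimate},
\[
|\psi_k(g_l)| \leq \mathit{const} \cdot C^k |k|!\; l^{2m} (\lambda/2)^{l-2m}.
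\]
Since $k$ is bounded below, $(l-k-m-1)!\,|k|!/l!$ is bounded by a polynomial in $l$. So $|\Sigma_l|$ is at most a polynomial in $l$ times $2^{-l}\sum_k (C\lambda)^k$. This proves convergence and holomorphic dependence.

Finally, work modulo $s^j$. Then $g_l \in \frakm^{3(l-2m-j)}$, whereas only monomials of order $2n \leq 2l + \mathit{const}$ contribute to $\Sigma_l$. So $\Sigma_l$ vanishes modulo $s^j$ for large $l$, which gives the last statement.
\end{proof}

A finite-dimensional left dg module over $F_b$ is a twisted homomorphism $(V,x,\pi)$ from $F_b$ to $\bC$. By \eqref{eq:induced}, it defines the Gevrey cocycle $\psi(c_0+\epsilon c_1) = \str \pi(c_0)$.

\begin{lemma} \label{th:integer}
For such a cocycle, suppose in addition that $\|\pi(v_i)\| \leq \rho$ for all $i$. Then, at $s = 1$, the number $\langle\psi,y\rangle$ is an integer.
\end{lemma}

\begin{proof}
Consider the odd operator $\mathbb{D} = \pi(y)+x$ on a finite-dimensional space. It satisfies $\mathbb{D}^2 = W + \pi(\Xi)$. On the sphere $W = \lambda$, the spectrum of $\mathbb{D}^2$ therefore has real part at least $\lambda/2$. For real $u>0$, set
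\[
I(u) = \Big(\frac{\pm u}{2\pi i}\Big)^m \int_{W \leq \lambda} \str\, e^{-(d_z+\mathbb{D})^2/u}.
\]
Only $k = 0$ occurs in \eqref{eq:polar}. The same computation in polar coordinates gives
\[
I(u) = \sum_{l \geq 2m} \Sigma_l \cdot \frac{1}{(l-m-1)!} \int_0^{\lambda/u} \sigma^{l-m-1} e^{-\sigma} d\sigma.
\]
By dominated convergence, $I(u) \rightarrow \langle\psi,y\rangle$ as $u \rightarrow 0$.

Now deform $\mathbb{D}$, keeping the spectrum of $\mathbb{D}^2$ on the sphere in the open right half plane. This changes $I(u)$ by a boundary integral which is exponentially small as $u \rightarrow 0$. By functional calculus and polar decomposition, we can make the boundary values into self-adjoint involutions. In that case, the limit of $I(u)$ is the Chern number of the class of $\mathbb{D}$ in $K^0(B^{2m},S^{2m-1}) = \bZ$ \cite{quillen85}, normalized so that the Bott generator has Chern number $1$.
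\end{proof}

\subsection{Conclusion}
We now put the pieces together.

\begin{proof}[Proof of Proposition \ref{th:pairing}]
Cover $\gamma(D)$ by finitely many neighbourhoods $U$ as in Proposition \ref{th:cocycles}. Represent $\varpi^*\scrN$ by a finite-dimensional $F_b$-module, pull that back by $r$, and let $\psi^{\scrN}$ be the associated cocycle.

By Proposition \ref{th:cocycles}(ii), on overlaps the local bases $\psi^\alpha_t$ are related by linear combinations and Gevrey coboundaries. In the same way, $\psi^{\scrN}$ is related to the local basis at $b$. The types of all the cochains that appear, and of their coboundaries for any $t \in \gamma(D)$, are bounded by a single constant. Choose $\rho$, $\lambda$ and $N$ so that Lemmas \ref{th:estimate}--\ref{th:integer} apply to all of them.

Let $\phi$ be one of the primitives, of degree $-1$. We can regard it as a cochain on every fibre, since the underlying graded space does not depend on $t$. Consider the holomorphic function $s \mapsto \langle \phi\,\partial_{\gamma(s)}, y\rangle$ on the interior of $D$. Its Taylor series at $0$ is the pairing of a coboundary with a cycle, hence zero. So the function vanishes identically.

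It follows that the numbers $\langle \psi^\alpha_{\gamma(s)}, y\rangle$ are the local coordinates of a well-defined holomorphic section
\[
c(s) \in \HP_0(\scrB_{\gamma(s)}).
\]
By Lemmas \ref{th:formal} and \ref{th:convergence}, $c(s)$ agrees to all orders at $s = 0$ with the flat section through $\ch(\scrE)$. Hence it equals that section. The number in Proposition \ref{th:pairing} is therefore $\langle \psi^{\scrN}, y\rangle$ at $s = 1$, which is an integer by Lemma \ref{th:integer}.
\end{proof}

\begin{corollary} \label{th:traces}
Let $\scrA$ be a smooth and proper dg algebra over $R$. The monodromy of $\HP_0(\scrA) \oplus \HP_1(\scrA)$ along any loop in $Z$ has integer supertrace.
\end{corollary}

\begin{proof}
Let $a$ be the base point, and $\scrB = \scrA_a^{\mathrm{op}} \otimes_\bC \scrA$. By the K\"unneth formula, $\HP_*(\scrB_t) = \HP_*(\scrA_a^{\mathrm{op}}) \otimes \HP_*(\scrA_t)$, with the connection acting on the second factor. Take both $\scrE$ and $\scrN$ to be the diagonal bimodule of $\scrA_a$. They induce the coevaluation and evaluation maps of a duality between $\HP_*(\scrA_a^{\mathrm{op}})$ and $\HP_*(\scrA_a)$; see \cite{tabuada}. The integer from Proposition \ref{th:pairing} is then the supertrace of the monodromy.
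\end{proof}

\section{Stokes data} \label{sec:stokes}
We use two results from the literature. The first is the main construction of \cite{ps}, summarized in Section 1.3 there. It builds on \cite{ps24} and \cite{pvv}.

\begin{theorem}[Pomerleano-Seidel] \label{th:ps}
Under Assumption \ref{th:divisor}, there is a $\bZ/2$-graded holonomic $\bC[q]\langle\partial_q\rangle$-module $\scrH$, with the following properties.

(i) $\scrH[q^{-1}]$ is the quantum connection.

(ii) Use the variable $t$ from \eqref{eq:fourier}. There are a nonzero polynomial $f(t)$, and a smooth and proper dg algebra $\scrA$ over $\bC[t,1/f]$, such that $\scrH[1/f] \cong \HP_*(\scrA)$. This isomorphism respects connections, and shifts the parity by $\dim_\bC M$.

(iii) The connection in (ii) has regular singularities, including at $t = \infty$.
\end{theorem}

Here $\scrH$ is the deformed $S^1$-equivariant symplectic cohomology of the divisor complement, with $u$ inverted. The algebra $\scrA$ is a dg model for a family constructed from the wrapped Fukaya category.

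The second result goes back to Malgrange \cite{malgrange}; we use the form in \cite[Section 5.2]{dhms}. Take a regular holonomic module on the $t$-line, with singularities at the $\lambda_i$. Its solution complex is described by a quiver $\mathsf{u}_i: \Psi \rightarrow H_i$, $\mathsf{v}_i: H_i \rightarrow \Psi$. The space $\Psi$ is the generic fibre, and $1 - \mathsf{v}_i\mathsf{u}_i$ is its monodromy around $\lambda_i$. Then the Fourier-Laplace transform has formal monodromies $T_i = 1 - \mathsf{u}_i\mathsf{v}_i$. For the ordering of the $\lambda_i$ given by the chosen direction, its Stokes matrices are
\begin{equation} \label{eq:malgrange}
S_+ = 1 + \sum_{i<j} \mathsf{u}_i\mathsf{v}_j, \qquad S_- = \sum_i T_i - \sum_{i>j} \mathsf{u}_i\mathsf{v}_j.
\end{equation}
Other conventions differ by inversion, transposition, or factors of the $T_i$. None of that affects Theorem \ref{th:main}(ii).

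\begin{proof}[Proof of Theorem \ref{th:main}]
The kernel and cokernel of $\scrH \rightarrow \scrH[q^{-1}]$ are holonomic and supported at $q = 0$. In terms of $t$, they are trivial connections. So the supertraces of the monodromy on $\bV$ and on $\HP_*(\scrA)$ agree, up to sign and an integer constant. Any loop can be moved off the zeros of $f$. Corollary \ref{th:traces} now proves (i).

The same comparison shows that $\scrH[q^{-1}]$ is regular as a module in $t$. So \eqref{eq:malgrange} applies to it, separately in each parity, with $\Psi$ dual to the fibre of $\bV$. Let $\scrO_\Psi \subset \End(\Psi)$ be the ring generated by the monodromy group. By (i), its elements have integer supertrace.

Consider the $\bZ$-span of the projections to the $H_i$, and of the elements $\mathsf{u}_i g \mathsf{v}_j$ for $g \in \scrO_\Psi$. This is a ring, because $\mathsf{v}_j\mathsf{u}_j \in \scrO_\Psi$. It contains $S_\pm$ and $T_i$, and also $T_i^{-1} = 1 + \mathsf{u}_i(1-\mathsf{v}_i\mathsf{u}_i)^{-1}\mathsf{v}_i$. Hence it contains $\scrO$. The supertrace of $\mathsf{u}_ig\mathsf{v}_j$ is zero for $i \neq j$, and is $\str(g\mathsf{v}_i\mathsf{u}_i) \in \bZ$ for $i = j$. This proves (ii).
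\end{proof}

\begin{proof}[Proof of Corollary \ref{th:factors}]
Write the supertrace as $\theta = \sum_k m_k\theta_k$, where the $\theta_k$ are the characters of distinct irreducible representations $W_k$, and $m_k \neq 0$. Automorphisms of $\bC$ fix $\theta$. By linear independence of characters, they permute the $W_k$.

Let $A \subset \prod_k \End(W_k)$ be the image of the integral group ring of the fundamental group. It spans that product over $\bC$. The bilinear form $\theta(gg')$ is nondegenerate on the product, and takes integer values on $A$. Pairing with a $\bC$-basis chosen inside $A$ embeds $A$ into a free abelian group of finite rank. So $A$ is an order in a finite-dimensional $\bQ$-algebra. Every irreducible complex representation of such an order can be realized over the ring of integers of a number field.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:simple}]
For $i \neq j$, put $s_{ij} = S_{ij} + S_{ji}$. This is an entry of one of the two Stokes matrices. Inserting projections between Stokes matrices, we see from Theorem \ref{th:main}(ii) that
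\begin{equation} \label{eq:cycles}
s_{i_1i_2} s_{i_2i_3} \cdots s_{i_ki_1} \in \bZ.
\end{equation}
In particular, $S_{ij}^2 \in \bZ$.

Consider the graph with an edge whenever $s_{ij} \neq 0$. Let $I_{ij} \subset \bC$ be the subgroup generated by the products of the $s$'s along walks from $i$ to $j$, including the empty walk if $i = j$. Then
\begin{equation} \label{eq:ideals}
I_{ii} = \bZ, \qquad I_{ij} = I_{ji}, \qquad I_{ij}I_{jk} \subset I_{ik}.
\end{equation}
So $I_{ij}$ is infinite cyclic if $i$ and $j$ lie in the same component of the graph, and zero otherwise. Define
\begin{equation} \label{eq:lattice}
\Lambda_k = \bigoplus_j I_{kj}A_j.
\end{equation}
By \eqref{eq:ideals}, this is preserved by $S$ and its transpose, and $[\Lambda_k,\Lambda_l) \subset I_{kl}$. Take the direct sum of one $\Lambda_k$ from each component.
\end{proof}

\section{The Gamma class} \label{sec:gamma}
We need the standard description of how the $A_i$ vary \cite[Sections 2 and 4]{ggi}. Deform the quantum product along a path in $H^2(M;\bC)$ on which the eigenvalues stay distinct. The basis $(A_i)$ then changes by signs, by reordering, and by mutations, which replace $A_i$ by $A_i - [A_i,A_j)A_j$ or by $A_i - [A_j,A_i)A_j$. For a line bundle $E$, translation by $2\pi i\, c_1(E)$ gives back the original connection, and acts on flat sections by $\Ch(E)^{\pm 1}$.

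The complement of the discriminant in $H^2(M;\bC)$ is connected. Hence multiplication by $\Ch(E)$ takes $(A_i)$ to a basis obtained from it by the moves just listed. This multiplication is unipotent, and preserves the pairing.

\begin{proof}[Proof of Theorem \ref{th:gamma}]
Use the notation of \eqref{eq:ideals} and \eqref{eq:lattice}. If $A_i' \in \Lambda_i$ and $A_j' \in \Lambda_j$, then both mutations of $A_i'$ by $A_j'$ lie in $\Lambda_i$. So for each line bundle $E$, there is a permutation $\sigma$ such that
\begin{equation} \label{eq:permutation}
\Ch(E)A_j \in \Lambda_{\sigma(j)} \quad \text{for all } j.
\end{equation}
As the pairing is preserved, $s_{ij} \in I_{\sigma(i)\sigma(j)}$ for all $i \neq j$.

We first show that the graph is connected. By what we just said, $\Ch(E)$ permutes the subspaces spanned by the components. Being unipotent, it preserves each of them. The classes $\Ch(E)$ generate the ring $H^*(M;\bC)$, so those subspaces are ideals. A local ring is not a direct sum of two nonzero ideals, so there is only one component.

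Since $\chi(\mathcal{O}_M,\mathcal{O}_M) = 1$, we may number the basis so that $A_1 = \widehat\Gamma_M$. Let $c_j$ be a generator of $I_{1j}$. Then $c_j^2 \in \bZ$, and $\bQ I_{ij} = \bQ c_ic_j$. If $s_{ij} \neq 0$, it lies in both $I_{ij}$ and $I_{\sigma(i)\sigma(j)}$. By connectedness, the class of $c_jc_{\sigma(j)}$ in $\bC^*/\bQ^*$ is independent of $j$; call it $c$. By \eqref{eq:permutation}, all diagonal entries of $\Ch(E)$ in the basis $(A_j)$ lie in $\bQ c$. Their sum is $\dim H^*(M;\bC)$, so $c$ is rational.

It follows that $\bQ\Lambda_1$ is preserved by every $\Ch(E)$. It contains $\widehat\Gamma_M$, hence contains $\widehat\Gamma_M\Ch(K^0(M) \otimes \bQ)$. The two spaces have the same dimension, so they are equal. This proves the first statement.

For the second, let $\Lambda$ be the sum of all those $\Lambda_k$ for which $c_k$ is rational. For two such indices, the elements of $I_{kl}$ are rational and have integer squares, so they are integers. Hence $\Lambda$ is a lattice on which the pairing is integral. By \eqref{eq:permutation} with $j = 1$, it contains $\widehat\Gamma_M\Ch(E)$ for every line bundle $E$. Under our hypothesis, it therefore contains $\widehat\Gamma_M\Ch(K^0(M))$. That lattice is unimodular, by Poincar\'e duality in $K$-theory, so it equals $\Lambda$. By construction, $\Lambda$ has a basis consisting of multiples of the $A_j$.
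\end{proof}

\begin{thebibliography}{99}
\bibitem{bps} S. Bai, D. Pomerleano, P. Seidel, \emph{$P$-adic Gamma classes and overconvergent Frobenius structures for quantum connections}, arXiv:2509.26295.
\bibitem{blanc} A. Blanc, \emph{Topological K-theory of complex noncommutative spaces}, Compos. Math. 152 (2016).
\bibitem{cecotti-vafa} S. Cecotti, C. Vafa, \emph{On classification of $N=2$ supersymmetric theories}, Comm. Math. Phys. 158 (1993).
\bibitem{chen} Z. Chen, \emph{On the exponential type conjecture}, arXiv:2409.03922.
\bibitem{cgm} A. Connes, M. Gromov, H. Moscovici, \emph{Conjecture de Novikov et fibr\'es presque plats}, C. R. Acad. Sci. Paris 310 (1990).
\bibitem{cuntz-quillen} J. Cuntz, D. Quillen, \emph{Cyclic homology and nonsingularity}, J. Amer. Math. Soc. 8 (1995).
\bibitem{dhms} A. D'Agnolo, M. Hien, G. Morando, C. Sabbah, \emph{Topological computation of some Stokes phenomena on the affine line}, Ann. Inst. Fourier 70 (2020).
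\bibitem{dubrovin} B. Dubrovin, \emph{Geometry and analytic theory of Frobenius manifolds}, Proceedings of the ICM (Berlin, 1998), Vol. II.
\bibitem{feigin-tsygan} B. Feigin, B. Tsygan, \emph{Additive K-theory and crystalline cohomology}, Funct. Anal. Appl. 19 (1985).
\bibitem{ggi} S. Galkin, V. Golyshev, H. Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).
\bibitem{ghikls} S. Galkin, J. Hu, H. Iritani, H. Ke, C. Li, Z. Su, \emph{Revisiting Gamma conjecture I: counterexamples and modifications}, arXiv:2405.16979.
\bibitem{getzler} E. Getzler, \emph{Cartan homotopy formulas and the Gauss-Manin connection in cyclic homology}, Israel Math. Conf. Proc. 7 (1993).
\bibitem{guzzetti} D. Guzzetti, \emph{Stokes matrices and monodromy of the quantum cohomology of projective spaces}, Comm. Math. Phys. 207 (1999).
\bibitem{hkls} J. Hu, H.-Z. Ke, C. Li, Z. Su, \emph{Gamma conjecture II via global Gamma-I}, arXiv:2606.07418.
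\bibitem{iritani} H. Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).
\bibitem{kkp} L. Katzarkov, M. Kontsevich, T. Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).
\bibitem{malgrange} B. Malgrange, \emph{\'Equations diff\'erentielles \`a coefficients polynomiaux}, Birkh\"auser, 1991.
\bibitem{pvv} A. Petrov, D. Vaintrob, V. Vologodsky, \emph{The Gauss-Manin connection on the periodic cyclic homology}, Selecta Math. 24 (2018).
\bibitem{ps} D. Pomerleano, P. Seidel, \emph{The quantum connection, Fourier-Laplace transform, and families of $A_\infty$-categories}, arXiv:2308.13567.
\bibitem{ps24} D. Pomerleano, P. Seidel, \emph{Symplectic cohomology relative to a smooth anticanonical divisor}, arXiv:2408.09039.
\bibitem{ps26} D. Pomerleano, P. Seidel, \emph{The quantum connection and its mod $p$ reduction}, arXiv:2606.28256.
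\bibitem{quillen85} D. Quillen, \emph{Superconnections and the Chern character}, Topology 24 (1985).
\bibitem{quillen89} D. Quillen, \emph{Algebra cochains and cyclic cohomology}, Publ. Math. IH\'ES 68 (1988).
\bibitem{sanda-shamoto} F. Sanda, Y. Shamoto, \emph{An analogue of Dubrovin's conjecture}, Ann. Inst. Fourier 70 (2020).
\bibitem{shokurov} V. Shokurov, \emph{Smoothness of a general anticanonical divisor on a Fano variety}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).
\bibitem{tabuada} G. Tabuada, \emph{Noncommutative motives}, University Lecture Series 63, Amer. Math. Soc., 2015.
\bibitem{toen-vaquie} B. To\"en, M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem{yashinski} A. Yashinski, \emph{Smooth deformations and the Gauss-Manin connection}, arXiv:1410.0715.
\end{thebibliography}

\end{document}
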